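\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathcal C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\w}{\mathbf w}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{Small cancellations and embedding theorems\\ for amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We develop a small cancellation method whose limit groups are amenable. We use it to prove that every countable amenable group embeds into a $2$--generated simple amenable group. The ambient group can be chosen verbally complete, with any two elements of the same finite order conjugate. In particular, there exist nontrivial finitely generated divisible amenable groups.
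\end{abstract}

\section{Introduction}

Small cancellation theory is the standard way to embed a countable group into a finitely generated group with prescribed properties. By results of Hall, Gorju\v skin and Schupp \cite{Hall,Gor,Sch}, every countable group embeds into a $2$--generated simple group. Osin \cite{Osi} proved that it also embeds into a $2$--generated group in which elements of equal order are conjugate, and into a $2$--generated verbally complete group. Here a group is \emph{verbally complete} if each of its elements is a value of each nontrivial word. Osin's groups are limits of relatively hyperbolic groups, and the construction gives no access to amenability. The aim of this paper is to add amenability to the properties that can be imposed in this way.

Every countable amenable group embeds into a $2$--generated amenable group, by the wreath product construction of \cite{NN}. Simplicity is much harder to obtain, since an infinite finitely generated simple group is never elementary amenable \cite{Chou}. The first amenable examples were found by Juschenko and Monod \cite{JM}. Periodic examples are due to Nekrashevych \cite{Nek}, and a finitely presented example was recently announced in \cite{OAI}. The strongest embedding theorem known to us is that of Kionke and Schesler \cite{KS}: every finitely generated \emph{residually finite} amenable group embeds into a finitely generated simple amenable group. Their groups are locally embeddable into finite groups. Hence they cannot contain a finitely presented group that is not residually finite, such as Houghton's amenable group $H_3$. Our first theorem covers all amenable groups.

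\begin{thm}\label{main}
Every countable amenable group embeds into a $2$--generated simple amenable group $S$. Moreover, $S$ can be chosen verbally complete and such that every isomorphism between finite subgroups of $S$ is induced by conjugation.
\end{thm}

There are continuum many finitely generated solvable groups, and a countable group contains only countably many of them. This gives the following.

\begin{cor}
There are continuum many pairwise non--isomorphic $2$--generated simple verbally complete amenable groups.
\end{cor}

Finitely generated divisible groups were first constructed by Guba \cite{Guba}, and verbally complete ones by Mikhajlovskii and Olshanskii \cite{MO}. As far as we know, no nontrivial finitely generated divisible group was known to be amenable. For periodic groups we control all conjugacy classes.

\begin{thm}\label{per}
Every countable periodic amenable group embeds into a finitely generated periodic simple amenable group $S$ in which any two elements of the same order are conjugate. Moreover, $S$ is verbally complete, and $C\cdot C=S$ for every nontrivial conjugacy class $C$.
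\end{thm}

Our method creates torsion. It therefore does not decide whether an infinite finitely generated amenable group can have finitely many conjugacy classes.

The idea is as follows. We work with groups acting on hyperbolic CAT(0) cube complexes, with the given amenable group as a vertex stabilizer. Such a group may have no finite quotients. We show that it nevertheless has quasiconvex subgroups whose coset spaces contain arbitrarily good F{\o}lner sets. We then make these subgroups finite in a quotient of the same kind. The quotient is far from amenable, but it contains one good F{\o}lner set, and later quotients cannot spoil it.

The scheme of Section 2 follows \cite{Osi}. Amenable limits of hyperbolic groups, of an elementary kind, appear in \cite{OOS}. We adapt several known techniques to complexes that are not locally finite: the windmills of \cite{DGO} and the projection axioms of \cite{BBF} in Section 4; Wise's walls \cite{Wise} in Sections 5 and 6 (compare \cite{MS,Osa}); the induction on height of Agol, Groves and Manning \cite{AGM,Ago} in Section 7; and Agol's colouring and gluing argument \cite{Ago} in Section 8. All these adaptations are proved in full. The only deep result we quote is Agol's theorem on cubulated hyperbolic groups.

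\section{Outline of the method}

Here we derive Theorems \ref{main} and \ref{per} from three results proved in Sections 4--8. Fix an infinite countable amenable group $R$.

\begin{defn}
The class $\C$ consists of groups $G\ge R$ with a distinguished element $u$ such that $R\cap uRu^{-1}=1$, equipped with an action on a CAT(0) cube complex $X$ satisfying the following conditions.
\begin{enumerate}
\item[(C1)] There are finitely many orbits of cubes, edge stabilizers are finite, and no element interchanges the two sides of a hyperplane.
\item[(C2)] $R$ is the stabilizer of a vertex $o$, and vertices outside $Go$ have finite stabilizers.
\item[(C3)] The $1$--skeleton of $X$ is hyperbolic.
\end{enumerate}
A \emph{$\C$--quotient} of $G$ is a quotient into which $R$ injects and which belongs to $\C$ for some complex, the distinguished element being the image of $u$. A subgroup $H\le G$ is \emph{tame} if it is finitely generated and its orbit map to the $1$--skeleton is a quasi--isometric embedding.
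\end{defn}

Cubical subdivision preserves these conditions, and can always be used to achieve the last part of (C1). We keep the same notation for elements and their images in quotients.

\begin{thm}\label{absorb}
Let $G\in\C$, let $A\le R$ be infinite, and let $t\in G$. Then $t\in\langle A,uAu^{-1}\rangle$ in some $\C$--quotient of $G$.
\end{thm}

\begin{thm}\label{finite}
Let $H_1,\dots,H_l$ be tame subgroups of $G\in\C$, and let $F_i\subset G\setminus H_i$ be finite. Then $G$ has a $\C$--quotient in which, for each $i$, the image of $H_i$ is finite and disjoint from the image of $F_i$.
\end{thm}

\begin{thm}\label{folner}
Let $G\in\C$, let $F\subset G$ be finite, and let $\e>0$. Then there are tame subgroups $H_1,\dots,H_l$ and a finite set $\Phi\subset\bigsqcup_i H_i\backslash G$ such that $|\Phi s\mathbin\triangle\Phi|<\e|\Phi|$ for all $s\in F$.
\end{thm}

These results combine as follows.

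\begin{thm}\label{limit}
Suppose that $R$ has elements of all finite orders, has no nontrivial finite normal subgroups, and contains an infinite $d$--generated subgroup $A_0$. Then $R$ embeds into a $(d+1)$--generated simple amenable group $S$ such that every element of $S$ is conjugate into $R$, and every isomorphism between finite subgroups of $S$ is induced by conjugation.
\end{thm}

\begin{proof}
The group $G_0=R*\langle u\rangle$ is an HNN extension of $R$ over the trivial group. Its action on the Bass--Serre tree puts it in $\C$. We construct a sequence of $\C$--quotients $G_0\to G_1\to\cdots$. Each step performs one of the countably many tasks below, and each task is performed infinitely often.

\smallskip
(1) \emph{Given $g\in G_0$, make $g\in\langle A_0,u\rangle$.} Apply Theorem \ref{absorb} to $A_0$.

(2) \emph{Given $g\in G_0$ and $w\in R\setminus\{1\}$, put $g$ in the normal closure of $w$.} Apply Theorem \ref{absorb} to the normal closure of $w$ in $R$, which is infinite.

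(3) \emph{Given $g\in G_0$, make $g$ of finite order or conjugate into $R$.} By \cite{Hag1}, $g$ fixes a vertex or translates along a combinatorial geodesic. In the first case there is nothing to do. In the second, $\langle g\rangle$ is tame and we apply Theorem \ref{finite}.

(4) \emph{Given two finite tuples in $G_0$ that currently define an isomorphism between finite subgroups, make them conjugate.} Form the corresponding HNN extension of $G_i$, with stable letter $t$. By (C1), each of the two finite subgroups fixes a vertex of $X$. Replace the vertices of the Bass--Serre tree by copies of $X$, and attach its edges at these fixed vertices. The new edges are separating and have finite stabilizers, so the HNN extension lies in $\C$. Apply Theorem \ref{absorb} to $t$ and $A=R$. The resulting group is a quotient of $G_i$.

(5) \emph{Given a finite set $F\subset G_0$ and a rational $\e>0$, produce a probability measure $\mu$ on the group with $\|\mu s-\mu\|_1<\e$ for $s\in F$.} Take $H_j$ and $\Phi$ from Theorem \ref{folner}, and make all $H_j$ finite by Theorem \ref{finite}. Send each coset $H_jg$ to the uniform measure on its finite image. This map is equivariant, so the average of these measures over $\Phi$ is the required $\mu$.

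\smallskip
The outcome of each task persists in further quotients; in (5) we push the measure forward. Let $S$ be the direct limit. It contains $R$, is generated by $A_0$ and $u$ by (1), and is amenable by (5). Finite groups are finitely presented, so an isomorphism between finite subgroups of $S$ lifts to $G_i$ for all large $i$. By (4) it is induced by conjugation. In particular, every element of finite order is conjugate into $R$. By (3), so is every other element. Hence $S$ is simple by (2).
\end{proof}

To apply the theorem we need a suitable group $R$.

\begin{lem}\label{eq}
Let $P$ be a countable amenable group, $g\in P$, and $w$ a nontrivial element of a free group $F=F(x_1,\dots,x_n)$. Then $g$ is a value of $w$ in some countable amenable group containing $P$.
\end{lem}

\begin{proof}
In $P\wr\Z/m$, every element of the diagonal copy of $P$ is an $m$th power. Iterating, we may assume that $P$ contains $g=g_1,g_2,\dots$ with $g_m^m=g_{m-1}$. These elements generate a divisible abelian group $D$.

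Let $w\in F^{(d)}\setminus F^{(d+1)}$ and $A=F/F^{(d)}$. By the Magnus embedding theorem, some Fox derivative $\alpha=\partial w/\partial x_i$ is nonzero in $\Z A$. In the unrestricted wreath product $D^A\rtimes A$, substitute $fx_i$ for $x_i$, where $f\in D^A$, and keep the other variables. The value of $w$ is then $\alpha f$. The group $A$ is left orderable, so $\Z A$ has no zero divisors. Since $D$ is divisible, $\alpha$ acts surjectively on $D^A=\operatorname{Hom}(\Z A,D)$. Choose $f$ so that $\alpha f$ equals $g$ at $1$ and is trivial elsewhere.

The subgroup of $P^A\rtimes A$ generated by $\bigoplus_AP$, $f$ and $A$ is an extension of $\bigoplus_AP$ by a countable solvable group. It is therefore amenable. We embed $P$ as the coordinate at $1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $P$ be the given group and $R_1=P\times\Z\times\mathbb Q/\Z$. Embed $R_i$ as a coordinate in $R_i\wr\Z$. By repeated use of Lemma \ref{eq}, embed $R_i\wr\Z$ in a countable amenable group $R_{i+1}$ in which every element of $R_i$ is a value of every nontrivial word. The union $R$ is amenable and verbally complete, and its nontrivial conjugacy classes are infinite. Apply Theorem \ref{limit} with $A_0=\Z$. The group $S$ is verbally complete because each of its elements is conjugate into $R$.
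\end{proof}

\begin{proof}[Proof of Theorem \ref{per}]
Let $A_0$ be the first Grigorchuk group, which is infinite, finitely generated, periodic and amenable \cite{Gri}. Let $R_1$ be the direct product of $A_0$ and the given group. Embed $R_i$ as a coordinate in the permutational wreath product $R_{i+1}=R_i\wr\operatorname{Sym}(i+1)$. The union $R$ is periodic and amenable, contains all finite groups, and has infinite nontrivial conjugacy classes. The group $S$ of Theorem \ref{limit} is periodic, and its conjugacy classes are determined by orders.

For each nontrivial word $w$ and each $n\ge 1$, some value of $w$ in a finite group has order exactly $n$ \cite{Ste}. Hence $S$ is verbally complete. For $m\ge2$ and $n\ge1$, some finite group contains two elements of order $m$ whose product has order $n$. This is trivial for $n=1$, and otherwise follows from residual finiteness of triangle groups. Hence $C\cdot C=S$.
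\end{proof}

\section{Preliminaries}

\noindent{\bf Cube complexes.} All distances are measured in $1$--skeleta, and points are vertices. We write $T^{+r}$ for the closed $r$--neighbourhood of $T$. A \emph{half--space} is the subcomplex spanned by the vertices on one side of a hyperplane. The \emph{carrier} of a hyperplane is the union of the closed cubes it crosses. Both are convex.

We use the following standard facts about a CAT(0) cube complex $X$ (see \cite{HW,Wise}). A convex subcomplex $Y$ has a $1$--Lipschitz nearest point projection $\pi_Y$. A hyperplane separates $\pi_Yx$ from $\pi_Yx'$ exactly when it crosses $Y$ and separates $x$ from $x'$. It separates $x$ from $\pi_Yx$ exactly when it separates $x$ from $Y$. If $C$ is convex, so is $\pi_YC$. The latter equals $C\cap Y$ if this is nonempty, and is otherwise one end of a product strip $\pi_YC\times[0,d(C,Y)]$ in $X$. If a hyperplane does not cross $Y$, its carrier has the same projection as its half--space disjoint from $Y$. Finally, a local isometry from a connected cube complex to $X$ is an embedding with convex image. We put
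$$d_Y(A)=\diam\pi_YA,\qquad d_Y(A,A')=d_Y(A\cup A').$$

A space with walls has a dual CAT(0) cube complex \cite{Sag,Nica}, whose hyperplanes correspond to the walls. The space maps equivariantly to the dual, and the distance between the images of two points is the number of walls separating them. If there are finitely many orbits of finite families of pairwise crossing walls, then the dual has finitely many orbits of cubes.

\medskip
\noindent{\bf Fine graphs.} A graph is \emph{fine} \cite{Bow} if each edge lies in only finitely many circuits of each length. We call a connected $G$--graph \emph{admissible} if it is hyperbolic and fine, has finitely many orbits of edges, and has finite edge stabilizers.

\begin{lem}\label{fine}
Suppose that a graph has a family of finite subgraphs, called cells, with each edge in finitely many cells. Suppose that every circuit of length $n$ is a sum mod $2$ of at most $f(n)$ cycles, each lying in a cell. Then the graph is fine.
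\end{lem}

\begin{proof}
Let the circuit contain an edge $e$. Consider the summands that can be reached from $e$ through a sequence of summands in which consecutive terms share an edge. Their sum is a nonzero cycle contained in the circuit, so it is the whole circuit. Thus the circuit lies in a finite subgraph depending only on $e$ and $n$.
\end{proof}

Let $G\in\C$. Each edge of $X$ lies in finitely many squares, and loops in $X$ have quadratic area. So the $1$--skeleton of $X$ is admissible.

\medskip
\noindent{\bf Tame subgroups.} Tameness is defined in the same way for any admissible $G$--graph, and is invariant under equivariant quasi--isometries. A tame subgroup $H$ is hyperbolic and has finite vertex stabilizers. A \emph{core} of $H$ is a nonempty connected $H$--invariant subgraph with finitely many orbits of vertices and edges. Cores are locally finite and quasi--isometrically embedded, so their bounded subsets are finite. For $G\in\C$, the stabilizer $G_U$ of a hyperplane $U$ is tame, with the carrier as a convex core.

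The next lemma is a substitute for local finiteness; compare \cite{MPW}.

\begin{lem}\label{pairs}
Let $H_1,H_2$ be tame subgroups with cores $T_1,T_2$ in an admissible $G$--graph. For each $r$ there is $b$ such that the pairs $(p,gH_2)$ with
$$p\in T_1\cap(gT_2)^{+r},\qquad \diam\big(T_1\cap(gT_2)^{+r}\big)>b$$
form finitely many $H_1$--orbits.
\end{lem}

\begin{proof}
Choose $q$ in the same intersection with $d(p,q)>b/2$. Join $p$ to $q$ by a geodesic of $T_1$, and join points near $p$ and $q$ by a geodesic of $gT_2$. These are uniform quasi--geodesics, so their Hausdorff distance is at most some $r'$ independent of $b$ and $g$.

Let $\alpha$ be an initial segment of the first path, of a fixed large length. We obtain a quadrangle $\alpha\sigma_2\beta\sigma_1$ of bounded perimeter, where $\beta\subset gT_2$ and $\sigma_1,\sigma_2$ have length at most $r'$. If $\alpha$ is long enough, its middle edge $e$ is a separating edge of $\alpha\cup\sigma_1\cup\sigma_2$ and lies in neither $\sigma_i$. Either $e$ lies in $\beta$, or the rest of the quadrangle contains an embedded path joining the ends of $e$, which must use an edge of $\beta$. Thus $e$ equals an edge $e'$ of $gT_2$, or lies with such an edge on a circuit of bounded length.

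Modulo $H_1$ there are finitely many choices of $(p,e)$. By fineness there are then finitely many choices of $e'$. Since edge stabilizers are finite, $e'$ lies in $gT_2$ for only finitely many cosets $gH_2$.
\end{proof}

\begin{cor}\label{inter}
Let $H_1,\dots,H_m$ be tame, with cores $T_1,\dots,T_m$.
\begin{enumerate}
\item[(a)] The group $I=\bigcap H_j$ is tame, and for each $r$ the set $T_1\cap T_2^{+r}\cap\dots\cap T_m^{+r}$ consists of finitely many $I$--orbits.
\item[(b)] Suppose that $G\in\C$ and that $T_1,T_2$ are convex in $X$. Then $H_1\cap gH_2g^{-1}$ is infinite only for $g$ in finitely many double cosets $H_1gH_2$, and $d_{T_1}(gT_2)$ is uniformly bounded for all other $g$.
\end{enumerate}
\end{cor}

\begin{proof}
(a) For $m=2$, finiteness follows from Lemma \ref{pairs}. Geodesics of $T_1$ between points of $T_1\cap T_2^{+r}$ stay in $T_1\cap T_2^{+r'}$ for some $r'$. Hence $I$ is quasiconvex in $H_1$, and so tame. The general case follows by induction.

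(b) Let $\delta$ be the hyperbolicity constant. Since quadrangles are thin, $d_{T_1}(gT_2)$ exceeds the diameter of $T_1\cap(gT_2)^{+2\delta}$ by at most a constant. The projection is unbounded if $H_1\cap gH_2g^{-1}$ is infinite. Now apply Lemma \ref{pairs} and (a).
\end{proof}

\begin{lem}\label{hull}
Let $H$ be a tame subgroup of $G\in\C$. The convex hull of any core $T$ of $H$ is $H$--cocompact.
\end{lem}

\begin{proof}
The hull is obtained by adding all geodesics between existing points $\dim X$ times in succession \cite[Lemma 6.4]{Bow2}. By hyperbolicity it lies in $T^{+r}$ for some $r$. Every hyperplane crossing the hull crosses $T$, and there are finitely many $H$--orbits of such hyperplanes. By Corollary \ref{inter}(a), only finitely many of them pass within $r+1$ of a given $p\in T$. A vertex of the hull within $r+1$ of $p$ is determined by the hyperplanes separating it from $p$. So there are finitely many such vertices, which proves the lemma.
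\end{proof}

\noindent{\bf Special groups.} We use Agol's theorem \cite{Ago}, together with results of Haglund and Wise \cite{HW,Hag2}, in the following form.

\begin{thm}\label{agol}
Let $Q$ act properly and cocompactly on a hyperbolic CAT(0) cube complex $Y$. Every finite index subgroup of $Q$ contains a finite index subgroup $Q_0\lhd Q$ that acts freely on $Y$ with special quotient. Let $A$ be the right--angled Artin group generated by the hyperplanes of $Y/Q_0$. Then $Q_0$ embeds in $A$, and $Y$ embeds $Q_0$--equivariantly as a convex subcomplex of the universal cover of the Salvetti complex of $A$. The subgroup $Q_0$ and the hyperplane stabilizers of $A$ are separable in $A$.
\end{thm}

\section{Small cancellation conditions}

From now on $G\in\C$, the complex is $X$, and $\delta\ge1$ is an integer hyperbolicity constant for $X$.

\begin{defn}\label{cone}
A \emph{cone system} is a $G$--invariant family of unbounded convex subcomplexes of $X$, called \emph{cones}, with finitely many orbits. Each cone $Y$ carries a subgroup $N_Y\le G$ acting cocompactly on $Y$, and an equivalence relation $\sim_Y$ on the hyperplanes crossing $Y$. Both depend equivariantly on $Y$. The system satisfies $C(B,M,L)$ if the following hold for every cone $Y$.
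\begin{enumerate}
\item[(S1)] $d_Y(Y')\le B$ for each cone $Y'\ne Y$, and $d_Y(\mathfrak h)\le B$ for each half--space $\mathfrak h$ disjoint from $Y$.
\item[(S2)] $d(x,nx)\ge L$ for $x\in Y$ and $n\in N_Y\setminus\{1\}$. The carriers of distinct $\sim_Y$--equivalent hyperplanes meet $Y$ in sets at distance at least $L$.
\item[(S3)] Each $\sim_Y$--class is $N_Y$--invariant. For $x\in Y$ and $n\in N_Y$, an even number of its members separate $x$ from $nx$.
\item[(S4)] If $x,x'\in Y$ and $d(x,N_Yx')\ge M$, then there is a class such that an odd number of its members separate $x$ from $x'$, and none of its members has carrier within $2B$ of $x$ or $x'$.
\end{enumerate}
\end{defn}

In this section and the next we fix such a system, and assume that
\begin{equation}\label{stand}
B\ge\delta,\qquad L\ge 1000B+M+2d(o,uo).
\end{equation}
Put $\theta=2B$, and let $K\lhd G$ be the subgroup generated by all $N_Y$.

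\begin{lem}\label{proj}
Let $Y\neq Y'$ be cones.
\begin{enumerate}
\item[(a)] If $d_Y(x,x')>B$, then $d(x,x')=d(x,Y)+d_Y(x,x')+d(Y,x')$.
\item[(b)] For every $x$, either $d_Y(x,Y')\le\theta$ or $d_{Y'}(x,Y)\le\theta$.
\item[(c)] If $d_{Y'}(x,x')>2\theta$, then $d_Y(x,Y')\le\theta$ or $d_Y(x',Y')\le\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
In (a), no hyperplane separates both $x$ and $x'$ from $Y$, by (S1). Counting hyperplanes gives the formula. For (b), suppose that $d_Y(x,Y')>B$. Then a hyperplane crossing $Y$ separates $\pi_Yx$ from $\pi_YY'$. Its half--space containing $x$ meets $Y$ and is disjoint from $Y'$. So $d_{Y'}(x,Y)\le2B$ by (S1). Part (c) follows from (b) and the triangle inequality.
\end{proof}

A set $Z$ \emph{touches} a cone $Y'$ if for each cone $Y\ne Y'$ there is $z\in Z$ with $d_Y(z,Y')\le\theta$. This holds if $Z$ meets $Y'$. By Lemma \ref{proj}(c) it also holds if $d_{Y'}(Z)>2\theta$.

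A \emph{chain} is a sequence $Z_0,Y_1,Z_1,\dots,Y_m,Z_m$ of sets $Z_i$ and cones $Y_i\neq Y_{i+1}$, such that $Z_{i-1}$ and $Z_i$ touch $Y_i$, and their projections to $Y_i$ are at distance greater than $10\theta$.

\begin{lem}\label{chain}
Consider a chain, and let $z\in Z_0$, $z'\in Z_m$.
\begin{enumerate}
\item[(a)] For each $i$, the point $\pi_{Y_i}z$ is within $2\theta$ of $\pi_{Y_i}Z_{i-1}$, and $\pi_{Y_i}z'$ is within $2\theta$ of $\pi_{Y_i}Z_i$.
\item[(b)] If $Y$ is a cone different from all $Y_i$, and $d_Y(Z_j)\le2\theta$ for all $j$, then $d_Y(z,z')\le6\theta$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) By symmetry it suffices to treat $z$. The case $i=1$ is trivial. For $i>1$, choose $p,p'\in Z_{i-1}$ with $d_{Y_{i-1}}(p,Y_i)\le\theta$ and $d_{Y_i}(p',Y_{i-1})\le\theta$. By induction $d_{Y_{i-1}}(z,p)>8\theta$, so $d_{Y_{i-1}}(z,Y_i)>\theta$. By Lemma \ref{proj}(b), $d_{Y_i}(z,Y_{i-1})\le\theta$. Hence $d_{Y_i}(z,p')\le2\theta$.

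(b) By (a), $d_{Y_i}(z,z')>2\theta$. So, with respect to $d_Y$, each $Y_i$ is within $\theta$ of $z$ or of $z'$. Consecutive terms of the sequence $z,Y_1,\dots,Y_m,z'$ are within $4\theta$ of each other. Some term within $\theta$ of $z$ is followed by a term within $\theta$ of $z'$, and the claim follows.
\end{proof}

The next result plays the role of the Greendlinger Lemma.

\begin{lem}\label{green}
Let $T\subset X$ be nonempty, let $\mathcal Z$ be a set of cones, and put $K_T=\langle N_Y:Y\in\mathcal Z\rangle$. Suppose that $K_T$ preserves $T$ and $\mathcal Z$, and that $d_Y(T)\le D$ for all cones $Y\notin\mathcal Z$, where $6\theta\le D\le L/10$. Then for each $k\in K\setminus K_T$ there are a cone $Y$ and $n\in N_Y\setminus\{1\}$ with
$$d_Y(nT,kT)\le2D.$$
\end{lem}

\begin{proof}
We construct increasing triples $(T_j,\mathcal Z_j,K_j)$ satisfying the same hypotheses, starting from $(T,\mathcal Z,K_T)$. Let $Z=T_j^{+1}$, and let $\mathcal N$ be the set of cones $Y\notin\mathcal Z_j$ with $d_Y(Z)>2\theta$. Put
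$$K_{j+1}=\langle K_j,\ N_Y\ (Y\in\mathcal N)\rangle,\quad T_{j+1}=K_{j+1}Z,\quad\mathcal Z_{j+1}=K_{j+1}(\mathcal Z_j\cup\mathcal N).$$
Since $K_j$ preserves $\mathcal N$, any $k\in K_{j+1}\setminus K_j$ can be written as $n_1\cdots n_mk_0$, with $k_0\in K_j$, $n_i\in N_{Y_i'}$ and $Y_i'\in\mathcal N$. Take $m$ minimal. Then $m\geq1$, $n_i\ne1$ and $Y_i'\ne Y'_{i+1}$.

Put $Z_i=n_1\cdots n_iZ$ and $Y_i=n_1\cdots n_iY_i'$. The projections of $Z_{i-1}$ and $Z_i$ to $Y_i$ have diameter in $(2\theta,D+2]$. By (S2), the distance between them is at least $L-D-2>10\theta$. So we have a chain from $Z$ to $kZ$. Lemma \ref{chain}(a) gives
$$d_{Y_1}(n_1T,kT)\le D+2+4\theta\le2D,$$
which is the conclusion for this $k$.

If $Y\notin\mathcal Z_{j+1}$, then every $K_{j+1}$--translate of $Z$ has projection of diameter at most $2\theta$ to $Y$. Lemma \ref{chain}(b) gives $d_Y(T_{j+1})\le6\theta\le D$, so the construction continues. The sets $T_j$ exhaust $X$ and cones are unbounded. Hence every cone lies in some $\mathcal Z_j$, and $K=\bigcup K_j$.
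\end{proof}

Call a path in $X$ \emph{minimal} if its image in $K\backslash X$ is a geodesic.

\begin{cor}\label{lift}
In the setting of Lemma \ref{green}, let $x\in T$ and $x'\in kT$, where $k\in K$. If $d(x,x')<L-2D$, or if $x$ and $x'$ are joined by a minimal path, then $k\in K_T$.
\end{cor}

\begin{proof}
Otherwise Lemma \ref{green} gives $d_Y(nx,x')\le2D$, and so $d_Y(x,x')\ge L-2D>2D$. In particular $d(x,x')\geq L-2D$. Moreover, $d(nx,x')<d(x,x')$ by Lemma \ref{proj}(a).
\end{proof}

\section{Cubulation of the quotient}

Let $\bar G=G/K$, and let $\bar X$ be the quotient of the $1$--skeleton of $X$ by $K$, with path metric $\bar d$. Let $\Delta\geq1$ bound the diameters of the finite complexes $N_Y\backslash Y$.

\begin{thm}\label{quot}
The group $\bar G$ is a $\C$--quotient of $G$. Its cube complex can be chosen equivariantly quasi--isometric to $\bar X$.
\end{thm}

Apply Corollary \ref{lift} with $T$ a single vertex, $\mathcal Z=\emptyset$ and $D=12B$. It shows that nontrivial elements of $K$ move every vertex by at least $L-24B$. So the $1$--skeleton of $X$ covers $\bar X$, and stabilizers of vertices and edges map isomorphically. In particular $R$ embeds in $\bar G$. If $a\in R$ and $auo\in Kuo$, then $auo=uo$ by (\ref{stand}). Hence $R\cap uRu^{-1}=1$ in $\bar G$.

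The images in $\bar X$ of squares and cones will be called \emph{cells}. They are finite, they form finitely many orbits, and each edge lies in finitely many of them.

\begin{lem}\label{adm}
The $\bar G$--graph $\bar X$ is admissible.
\end{lem}

\begin{proof}
Lift a closed path of length $\ell\geq 1$ to a path $p$ from $x$ to $kx$. If $k\ne1$, Lemmas \ref{green} and \ref{proj}(a) give a cone $Y$ and a geodesic from $x$ to $kx$ through $q=\pi_Yx$ and $q'=\pi_Ykx$, such that
$$d(q,q')\ge L-24B,\qquad d(N_Yq,q')\le24B.$$
So the closed path can be shortened using at most $\ell^2$ squares and one cone. If $k=1$, it is filled by squares. Lemma \ref{fine} shows that $\bar X$ is fine.

For hyperbolicity it suffices to show that the closed path has a non--geodesic subpath of length at most $\ell_0=\Delta+100B$. This gives a linear isoperimetric inequality \cite[III.H.2.9]{BH}. Suppose there is no such subpath. Then $p$ is an $\ell_0$--local geodesic. By \cite[III.H.1.13]{BH}, $k\ne1$, and $p$ has vertices within $4\delta$ of $q$ and of $q'$. The subpath between these vertices is not minimal, so it is longer than $\ell_0$. It stays within $10\delta$ of $Y$, whose image has diameter at most $\Delta$. Hence its initial segment of length $\ell_0$ is not minimal, a contradiction.
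\end{proof}

Consider the equivalence relation on the hyperplanes of $X$ generated by all the $\sim_Y$. Let $W$ be one of its classes. The \emph{wall} $\w$ is the set of images in $\bar X$ of the edges dual to members of $W$. The walls partition the edges of $\bar X$.

For $k\in K$, take the parity of the number of members of $KW$ separating $x$ from $kx$. This is a homomorphism $K\to\Z/2$, independent of $x$. It vanishes on every $N_Y$ by (S3). So closed paths in $\bar X$ cross $\w$ an even number of times, and $\w$ divides the vertices of $\bar X$ into two sides.

Given $U,U'\in W$, take a shortest sequence $U=U_0\sim_{Y_1}U_1\sim_{Y_2}\dots\sim_{Y_m}U_m=U'$. By (S2), the carriers $Z_i$ of the $U_i$ and the cones $Y_i$ form a chain. Lemma \ref{chain}(a) gives
\begin{equation}\label{long}
d_{Y_i}(z,z')\ge L-4\theta\qquad(z\in Z_0,\ z'\in Z_m).
\end{equation}
Let $T$ be the union of the carriers of members of $W$, and let $\mathcal Z$ be the set of cones crossed by members of $W$. By (S3), $K_T$ preserves $W$. By Lemma \ref{chain}(b), $d_Y(T)\le6\theta$ for $Y\notin\mathcal Z$. Corollary \ref{lift} now gives:
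\begin{equation}\label{one}
\text{a minimal path crosses members of at most one translate $kW$, $k\in K$.}
\end{equation}

\begin{lem}\label{walltame}
The stabilizer in $\bar G$ of each wall $\w$ is tame with respect to $\bar X$.
\end{lem}

\begin{proof}
Let $\Theta$ be the graph whose vertices are the edges of $\w$, two of them being adjacent if they lie in a common cell. It is connected and locally finite, and the stabilizer acts on it properly and cocompactly. We must bound distances in $\Theta$ in terms of $\bar d$.

Lift a geodesic between endpoints of two edges of $\w$ to a minimal path from $z\in T$ to $z'$. By Corollary \ref{lift}, the corresponding lifts of both edges are dual to members of $W$. Take a chain as above with $z\in Z_0$ and $z'\in Z_m$. We claim that the distance in $\Theta$ is at most $d(z,z')$, and argue by induction on $m$.

For $m=0$ this follows from convexity of the carrier. Otherwise let $p=\pi_{Y_1}z\in Z_0\cap Y_1$, and choose $q\in Z_1\cap Y_1$ within $2\theta$ of $\pi_{Y_1}z'$. By Lemma \ref{proj}(a) and (\ref{long}),
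$$d(z,z')\ge d(z,p)+1+d(q,z').$$
The edge dual to $U_0$ at $p$ and the edge dual to $U_1$ at $q$ both lie in $Y_1$. The claim follows.
\end{proof}

\begin{lem}\label{sep}
Two vertices of $\bar X$ at distance $\ell$ are separated by at least $\ell/\Delta$ walls.
\end{lem}

\begin{proof}
Lift a geodesic between them to a minimal path from $x$ to $x'$. By (\ref{one}), it suffices to find $\ell/\Delta$ classes $W$ having an odd number of members that separate $x$ from $x'$.

Call a cone $Y$ \emph{long} if $d_Y(x,x')\ge L-4\theta$. By minimality and Lemma \ref{proj}(a), a long cone satisfies
$$M\le d_Y(x,x')=d(\pi_Yx,N_Y\pi_Yx')\le\Delta.$$
If two members of a class $W$ separate $x$ from $x'$, then all cones of the chain between them are long, by (\ref{long}). So a separating hyperplane that crosses no long cone is the only separating member of its class.

Let $Y$ be long, and let $\kappa$ be the $\sim_Y$--class given by (S4) for $\pi_Yx$ and $\pi_Yx'$. If $Y'$ is another long cone, then $\pi_YY'$ lies within $\theta$ of one of these two points, by Lemma \ref{proj}(c). Thus no member of $\kappa$ crosses $Y'$. It follows that all separating members of the class $W\supset\kappa$ belong to $\kappa$, and their number is odd.

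We have found one class for each long cone, and one for each separating hyperplane that crosses no long cone. These classes are distinct. Each long cone is crossed by at most $\Delta$ of the $\ell$ separating hyperplanes, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quot}]
Let $X'$ be the cube complex dual to the walls, and $\iota$ the natural map from the vertices of $\bar X$ to $X'$. By Lemma \ref{sep}, $\iota$ is injective and is a quasi--isometric embedding.

\emph{Cocompactness.} Let $T_\w$ be the union of the edges of $\w$ and the cells containing them. It is a core of the stabilizer of $\w$. Suppose that no cell contains edges of both $\w$ and $\w'$. Since the graphs $\Theta$ are connected, each of the two walls lies on one side of the other. The intersection of the two remaining sides has no outgoing edges, so it is empty. Thus crossing walls share a cell, and there are finitely many orbits of crossing pairs.

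Consider a finite family of pairwise crossing walls. Their cores are uniformly quasiconvex and pairwise intersecting. Let $T_{\w_0}$ be the one farthest from a base point, and let $p$ be its nearest vertex to that point. By thinness of triangles, $p$ is within a uniform distance $r$ of all the other cores. Corollary \ref{inter}(a) shows that there are finitely many orbits of triples $(\w_0,p,\w)$, where $\w$ crosses $\w_0$ and $p\in T_{\w_0}\cap T_\w^{+r}$. The stabilizer of $(\w_0,p)$ is finite, so there are finitely many orbits of families. Hence $X'$ has finitely many orbits of cubes. Therefore $\iota$ is a quasi--isometry, and $X'$ is hyperbolic.

\emph{Stabilizers.} The stabilizer of an edge of $X'$ has bounded orbits and lies in a tame subgroup, so it is finite. Let $x^*$ be a vertex of $X'$ with infinite stabilizer $A$. Fix a vertex $x_0\in\bar X$. Its $A$--orbit is bounded. Choose a vertex $x$ and a number $m$, with $m$ minimal, such that $\bar d(x,ax_0)\le m$ for infinitely many $a\in A$.

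Suppose that a wall $\w$ separates $\iota x$ from $x^*$. The stabilizer of $\w$ in $A$ is finite, and only finitely many walls separate $x^*$ from $\iota x_0$. So $\w$ separates $x$ from $ax_0$ for all but finitely many $a$. Only finitely many edges of $\w$ lie within $m$ of $x$. Hence one of them lies on a geodesic $[x,ax_0]$ of length at most $m$ for infinitely many $a$. One of its endpoints contradicts the minimality of $m$.

Thus $x^*=\iota x$. Since $\iota$ is injective, $A$ is the stabilizer of $x$, and (C2) follows. It remains to subdivide $X'$.
\end{proof}

\section{Cones with small cancellations}

We give two constructions of cone systems. In both, $B$ and $M$ are fixed first and $L$ can then be taken arbitrarily large.

\begin{lem}\label{deep}
Let $Q$ act properly and cocompactly on a hyperbolic CAT(0) cube complex $Y$, let $Q_1\le Q$ have finite index, and let $B\ge1$. There is $M$ with the following property. For every $L$, there are a finite index subgroup $N\lhd Q$ contained in $Q_1$ and a $Q$--invariant equivalence relation on the hyperplanes of $Y$ that satisfy (S2)--(S4).
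\end{lem}

\begin{proof}
Take $Q_0\le Q_1$ and $A$ from Theorem \ref{agol}, and let $V$ be the standard generating set of $A$. We identify the vertices of $Y$ with elements of $A$. The group $Q$ permutes the oriented hyperplanes of $Y/Q_0$. So its action on $Y$ extends to an action on the universal cover of the Salvetti complex that normalizes $A$. Put $\theta=2B$ and $M_0=4|V|(\theta+1)$. Choose a finite set $E\subset A$ such that $Q_0E$ is the vertex set of $Y$.

By separability, there is a fully invariant finite index subgroup $A'\le A$ such that:
\begin{enumerate}
\item[(i)] nontrivial elements of $A'$ have length at least $L$;
\item[(ii)] distinct hyperplanes whose carriers meet the ball of radius $L+M_0+\theta$ about $1$ lie in distinct $A'$--orbits;
\item[(iii)] if $e,e'\in E$, $|h|\le M_0$ and $e'he^{-1}\in Q_0A'$, then $e'he^{-1}\in Q_0$.
\end{enumerate}
Let $A''$ be the subgroup generated by the squares of elements of $A'$. Declare two hyperplanes equivalent if they lie in the same $A''$--orbit. Let $c(x,x')$ be the mod $2$ sum of the $A''$--orbits of the hyperplanes separating $x$ from $x'$. For $a\in A''$, the sum $c(x,ax)$ is independent of $x$ and defines a homomorphism on $A''$. Its kernel $A^*$ has finite index in $A$, and is normalized by $A$ and $Q$. Put $N=Q_0\cap A^*$. Then (S3) holds by construction, and (S2) follows from (i) and (ii).

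To prove (S4) with $M=M_0+1$, let $x,x'\in Y$ and $g=x^{-1}x'$. Suppose that each orbit occurring in $c(1,g)$ has a member whose carrier is within $\theta$ of $1$ or $g$. We must show that $d(x,Nx')\le M_0$.

Fix $s\in V$, and let $\rho_s$ be the retraction of $A$ onto $A_s=\langle V\setminus\{s\}\rangle$. The hyperplanes labelled $s$ are the edges of a tree whose vertices are the cosets of $A_s$. In the quotient of this tree by $A''$, the $s$--part of $c(1,g)$ is a mod $2$ chain with boundary $[1]+[g]$. So its support connects $[1]$ to $[g]$. Each edge of the support has both ends of the form $[v]$, or both of the form $[gv]$, with $|v|\le\theta+1$. Hence $[v]=[gv']$ for some such $v,v'$. This means that $v^{-1}gv'\in A_sA''$. Since $\rho_s(A'')\le A''$, we obtain
$$g\equiv v_s\,\rho_s(g)\,v_s'\pmod{A''},\qquad |v_s|,|v_s'|\le2\theta+2 .$$
Substitute these congruences into one another, for all $s\in V$ in turn. The retractions do not increase length, and their composition is trivial. So $g=ah$ with $a\in A''$ and $|h|\le M_0$.

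Now $c(1,a)=c(1,g)+c(1,h)$, and each orbit occurring in this sum has a member within $M_0+\theta$ of $1$. The corresponding sum of $A'$--orbits is zero, because it defines a homomorphism on $A'$ and $a$ is a product of squares. By (ii), $c(1,a)=0$, that is, $a\in A^*$.

Finally, $a_1=xax^{-1}=x'h^{-1}x^{-1}$ belongs to $A^*$ and to $Q_0e'h^{-1}e^{-1}Q_0$ for some $e,e'\in E$. By (iii), $a_1\in Q_0$. Thus $a_1\in N$, and $d(x,a_1^{-1}x')=|h|\le M_0$.
\end{proof}

The second construction uses a single relator.

\begin{proof}[Proof of Theorem \ref{absorb}]
If $t\in R$, multiply it by a nontrivial element of $uAu^{-1}$. So we may assume that $to\ne o$. After subdividing $X$, all distances between vertices of $Go$ are even. For a large odd $n$, consider
$$r=t\,a_1\,(ua_2u^{-1})\,a_3\cdots(ua_{n-1}u^{-1})\,a_n=s_0a_1s_1a_2\cdots s_{n-1}a_n,$$
where $a_i\in A$, $s_0=t$, and $s_i=u^{\pm1}$ for $0<i<n$. It suffices to find a $\C$--quotient in which $r=1$.

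Let $I(s)$ be the convex hull of $o$ and $so$, which is finite. Let $b$ be the maximum of $d(o,so)$ for $s\in\{t^{\pm1},u^{\pm1}\}$, and let $\mathcal E$ be the set of edges at $o$ in these four hulls. The link of $o$ is locally finite, and edge stabilizers are finite. Since $A$ is infinite, we can choose $a_1,\dots,a_n$ successively so that, for all $e,e'\in\mathcal E$:
\begin{enumerate}
\item[(i)] $a_i^{-1}e$ and $e'$ are at distance at least $3$ in the link of $o$;
\item[(ii)] the pair $\{a_i^{-1}e,e'\}$ is not a $G$--translate of a pair of edges in one of the four hulls, nor of a pair $\{a_j^{-1}e'',e'''\}$ with $j\neq i$ and $e'',e'''\in\mathcal E$.
\end{enumerate}
Extend $s_i$ and $a_i$ periodically to $i\in\Z$. Put $r_0=1$, $r_{i+1}=r_is_ia_{i+1}$ and $o_i=r_io$. The \emph{block} $r_iI(s_i)$ joins $o_i$ to $o_{i+1}$. By (i), the blocks glued end to end map to $X$ by a local isometry. So their union $Y$ is convex, and $r$ translates it by $n$ blocks. A \emph{turn} is a pair of edges at some $o_i$ that lie in different blocks. We take the translates of $Y$ as cones, with $N_Y=\langle r\rangle$.

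We check (S1) with $B=4b+\delta$. Let $C$ be convex and disjoint from $Y$. Then $\pi_YC$ contains no turn, since the product strip would give an edge spanning squares with both edges of the turn, contrary to (i). So $d_Y(C)\le b$.

It remains to consider a translate $fY$ with $\diam(Y\cap fY)>4b$. The intersection contains turns at three consecutive vertices $o_i,o_{i+1},o_{i+2}$. By (ii), a turn of $Y$ at $o_i$ that lies in $fY$ is a turn of $fY$ at some $fo_j$ with $j\equiv i\pmod n$. The indices $j$ obtained from consecutive vertices differ by at most $b$, and we take $n>b+1$. So they are consecutive, and some $fr^m$ fixes $o_i,o_{i+1},o_{i+2}$. One of the two blocks between these vertices is a translate of $I(u^{\pm1})$. As $R\cap uRu^{-1}=1$, we get $fr^m=1$. This proves (S1), and shows that the stabilizer of $Y$ is $\langle r\rangle$.

Each hyperplane of $Y$ crosses one block and separates the two ends of $Y$. Number these hyperplanes $U_j$, $j\in\Z$, block by block, so that $rU_j=U_{j+\ell}$. Here $\ell\ge n$ is even. Put $U_j\sim U_{j'}$ if $j\equiv j'\pmod{\ell/2}$. A vertex $x\in Y$ is separated from $rx$ by exactly one hyperplane of each $\langle r\rangle$--orbit. This gives (S3), while (S2) holds with $L\to\infty$ as $n\to\infty$.

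For (S4), assign to each vertex of $Y$ the number of a hyperplane in a block containing it. Differences of numbers agree with distances up to an error of $4b$. Replacing $x'$ by an $\langle r\rangle$--translate, we may assume that the numbers of $x$ and $x'$ differ by at most $\ell/2$. If $d(x,x')\ge M=20B$, take $j$ halfway between these numbers. Then $U_j$ is the only member of its class separating $x$ from $x'$. For large $n$, no member of this class has carrier within $2B$ of either point.

Since $B$ and $M$ do not depend on $n$, Theorem \ref{quot} applies for large $n$.
\end{proof}

\section{Tame subgroups and quotients}

\begin{proof}[Proof of Theorem \ref{finite}]
By Lemma \ref{hull}, each $H_i$ has a convex core $T_i$. We regard cosets belonging to different indices $i$ as different. A \emph{clique} is a finite nonempty set of cosets $gH_i$ such that the subgroups $gH_ig^{-1}$ have infinite intersection.

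This intersection is an infinite subgroup of a hyperbolic group, so it contains an element of infinite order. Each of the cores $gT_i$ contains a geodesic line joining the two limit points of this element, and these lines are uniformly close to each other. By Lemma \ref{pairs}, there are finitely many $G$--orbits of cliques. Let the \emph{height} $h$ be the largest size of a clique, with $h=0$ if there are none. We argue by induction on $h$. If $h=0$, all $H_i$ are finite and there is nothing to prove.

{\bf Step 1. The cones.} For a clique $\mathbf c$ of size $h$, let $Q_{\mathbf c}$ be its setwise stabilizer. It contains the corresponding intersection with finite index, so it is tame by Corollary \ref{inter}(a). By maximality of $h$, the group $Q_{\mathbf c}\cap gH_ig^{-1}$ is finite unless $gH_i\in\mathbf c$. In particular $Q_{\mathbf c}\cap Q_{\mathbf c'}$ is finite for $\mathbf c\ne\mathbf c'$.

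By Corollary \ref{inter}(b), the hyperplanes $U$ with $Q_{\mathbf c}\cap G_U$ infinite form finitely many $Q_{\mathbf c}$--orbits. Choose, equivariantly in $\mathbf c$, convex cores $Y_{\mathbf c}$ of $Q_{\mathbf c}$ that are crossed by all these hyperplanes. They will be our cones. Corollary \ref{inter}(b) gives $B\ge\delta$ satisfying (S1). It also gives $D\ge12B$ such that $d_{Y_{\mathbf c}}(gT_i)\le D$ whenever $gH_i\notin\mathbf c$.

Apply Lemma \ref{deep} to one cone in each orbit, with $Q_1$ the intersection of the clique. For a fixed $M$ and arbitrarily large $L$, we obtain a cone system satisfying $C(B,M,L)$. Take $L\geq100D$ satisfying (\ref{stand}), and let $\bar G=G/K$ be the $\C$--quotient given by Theorem \ref{quot}.

Lemma \ref{green} applies to $T=T_i$, with $\mathcal Z$ the set of cones whose clique contains the coset $H_i$. Here $K_T\le H_i$. By Corollary \ref{lift}, the image of $T_i$ in $\bar X$ is $K_T\backslash T_i$, and it is convex. So the image $\bar H_i$ of $H_i$ is tame.

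Suppose that $g\in F_i$ and $g\in kH_i$ with $k\in K$. Then $gT_i=kT_i$ and $k\notin K_T$. So $d(x,gx)\ge L-2D$ for $x\in T_i$, which is impossible for large $L$. Thus the image of $F_i$ is disjoint from $\bar H_i$. It remains to show that the family $\bar H_1,\dots,\bar H_l$ has height less than $h$.

{\bf Step 2. Lifting a ray.} Let $T$ be a translate of some $T_i$, and let $\gamma$ be a minimal ray in $X$ on which the function $f(x)=d(x,KT)$ is bounded. We claim that $\gamma$ stays within bounded distance of a single $K$--translate of $T$.

Remove an initial segment of $\gamma$ so that the minimum $m$ of $f$ is attained infinitely often, including at the initial point $x$. We may assume that $d(x,z)=m$ with $z\in T$. Let $x'\in\gamma$ satisfy $d(x,x')>2m+\Delta$ and $d(x',z')=m$, where $z'\in kT$ and $k\in K$. Since $T$ is convex, it suffices to show that $k\in K_T$ for every such $x'$.

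Otherwise Lemma \ref{green} gives $Y$ and $n$ with $d_Y(nT,kT)\le2D$. Since $\gamma$ is minimal, one of $x,x'$ is at distance greater than $m$ from $Y$. The two cases are symmetric, so assume it is $x'$. Lemma \ref{proj}(a) gives $d_Y(x',z')\le B$, and therefore $d_Y(nz,x')\le3D$.

Put $a=d_Y(x,z)$ and $b=d_Y(x,x')$. Then $a+b\ge L-3D$ by (S2). If $b>B$, then minimality of $\gamma$ and Lemma \ref{proj}(a) give $b\le d_Y(x,n^{-1}x')\le a+3D$. So $b\le a+3D$ in all cases. Since $d(x,z)\le d(x,nz)$, the same argument gives $a\le b+3D$. Hence $a,b\ge L/2-3D$.

By Lemma \ref{proj}(a), $m\ge a+d(Y,z)$, and $\pi_Yx'$ lies on a geodesic from $x$ to $x'$. So some vertex $x''$ of $\gamma$ is within $2\delta$ of $\pi_Yx'$. Then
$$f(x'')\le d(x'',nz)\le2\delta+3D+d(Y,z)<m.$$
This contradiction proves the claim.

{\bf Step 3. The height drops.} Suppose that $\bar G$ has a clique of size $h$. Its intersection contains an element of infinite order. So some geodesic ray in $\bar X$ stays near the images of all $h$ corresponding cores. Lift it to a minimal ray $\gamma$.

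By Step 2, the $h$ cosets have lifts to $G$ whose cores all lie within bounded distance of every point of $\gamma$. By Corollary \ref{inter}(a), these lifts form a clique $\mathbf c$, and $\gamma$ stays within bounded distance of $Y_{\mathbf c}$. But $Y_{\mathbf c}$ has finite image in $\bar X$, while the image of $\gamma$ is unbounded. So the height drops, and the induction is complete.
\end{proof}

\section{F{\o}lner sets}

We now prove Theorem \ref{folner}. This is the only place in Sections 3--8 where amenability of $R$ is used. We first cut $X$ at random into locally finite parts with small boundary. We then build finitely many cocompact convex subcomplexes with the same local statistics.

\medskip
\noindent{\bf Random tiles and colours.} A \emph{corner} is a pair of edges with a common vertex. Fix an edge $e_0$. For each $s\in F\cup\{1\}$, join $e_0$ to $se_0$ by a sequence of at most $\ell$ corners. Let $\mathcal K$ be the finite set of corners that occur; we include $(e_0,e_0)$. Fix $\eta>0$.

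By Theorem \ref{finite}, there is $K_0\lhd G$ such that:
\begin{itemize}
\item $K_0$ acts freely on the vertices of $X$;
\item $K_0\cap G_U$ has finite index in $G_U$ for every hyperplane $U$;
\item no hyperplane crosses one of its $K_0$--translates.
\end{itemize}
Indeed, apply the theorem to representatives of the hyperplane stabilizers and to the trivial subgroup. Separate $G_U$ from representatives of the finitely many double cosets $G_UgG_U$ for which $gU$ crosses $U$. Separate the trivial subgroup from the nontrivial elements of representatives of the finite vertex stabilizers.

Let $\mathcal G$ be the graph whose vertices are the $K_0$--orbits of hyperplanes, two orbits being adjacent if they have crossing members. It has bounded degree and no loops.

We partition the edges at each vertex $x$ into finite \emph{tiles}. If $x\notin Go$, it has finite valence and we use a single tile. For the other vertices, let $e_1,\dots,e_m$ represent the $R$--orbits of edges at $o$, and fix a finite nonempty set $\Omega\subset R$. For an edge $e$ at $x\in Go$, put
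$$\Omega(x,e)=\bigcup\{g\Omega:\ go=x\text{ and }ge_i=e\text{ for some }i\}.$$
This is a finite set whose elements are distinct modulo $K_0$. Give the elements of $G/K_0$ independent uniform random numbers in $[0,1]$. Two edges $e,e'$ at $x$ belong to the same tile if the smallest numbers in $\Omega(x,e)$ and $\Omega(x,e')$ occur at the same element. The probability of this is
$$\frac{|\Omega(x,e)\cap\Omega(x,e')|}{|\Omega(x,e)\cup\Omega(x,e')|}.$$
If $\Omega$ is a sufficiently good left F{\o}lner set of $R$, this ratio is as close to $1$ as we wish for any given finite set of orbits of corners. Each tile at $x\in Go$ is contained in a translate of the finite set $\Omega^{-1}\{e_1,\dots,e_m\}$.

Next give the vertices of $\mathcal G$ independent uniform colours in $\{1,\dots,k\}$. Change the colour of a vertex to $0$ in either of two cases:
\begin{itemize}
\item it received the same colour as a neighbour;
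\item an edge dual to one of its hyperplanes spans a square, at some vertex, with an edge of a different tile.
\end{itemize}
Call the resulting colouring $c$. Hyperplanes and edges inherit colours. The tiles and colours are $K_0$--invariant, and their law is $G$--invariant. Each hyperplane crosses boundedly many $K_0$--orbits of squares. So we can choose $\Omega$ and $k$ such that, for each corner in $\mathcal K$,
\begin{equation}\label{good}
\mathbb P(\text{both edges have nonzero colour and lie in one tile})\ge1-\eta .
\end{equation}

The \emph{label} of a hyperplane of colour $j\ge1$, and of its dual edges, is the pair $(j,f)$, where $f$ is the restriction of $\min(c,j)$ to the ball of radius $j$ about it in $\mathcal G$. A \emph{star} at $x$ is the set of edges of nonzero colour in one tile at $x$, together with their labels, provided this set is nonempty.

Let $p(\sigma)$ be the probability that $\sigma$ occurs as a star. It is $G$--invariant. It is also rational, since the event depends only on finitely many initial colours and on the order of finitely many random numbers. We consider only stars with $p(\sigma)>0$. They form finitely many orbits and have finite stabilizers $G_\sigma$. The definitions give the following property.

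\begin{enumerate}
\item[($*$)] Let $e$ be an edge of a star $\sigma$ at $x$, with label $(j,f)$. Let $e'$ be an edge spanning a square with $e$ at $x$, and let $j'$ be the value of $f$ on its hyperplane. If $j'=0$, then $e'\notin\sigma$. If $j'=j$, then $e'\in\sigma$ and its colour exceeds $j$. If $0<j'<j$, then $e'\in\sigma$, its colour is $j'$, and its label is determined by $(j,f)$.
\end{enumerate}

\noindent{\bf Balanced families.} A \emph{piece of level $j$} consists of a convex subcomplex $Z\subset X$, a subgroup $H\le G$ acting on $Z$ cocompactly and freely on vertices, and an $H$--equivariant choice of a star $\sigma_x$ at each vertex $x\in Z$. We require the following.
\begin{enumerate}
\item[(P1)] The edges of $Z$ at $x$ are exactly the edges of $\sigma_x$ of colour greater than $j$.
\item[(P2)] If $[x,x']$ is an edge of $Z$ spanning a square with an edge $e\in\sigma_x$ of colour at most $j$, then the edge of this square parallel to $e$ belongs to $\sigma_{x'}$ and has the same label.
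\end{enumerate}
The group $H$ is then tame. A finite family of pieces $(Z_i,H_i)$, with repetitions allowed, is \emph{balanced} if there is $C>0$ such that for every star $\sigma$,
\begin{equation}\label{bal}
\#\{(i,H_ig):\ g\sigma\text{ is one of the chosen stars of }Z_i\}=Cp(\sigma).
\end{equation}
Each $H_i$--orbit of vertices whose stars lie in $G\sigma$ contributes $|G_\sigma|$ to the left side. If we replace the $H_i$ by finite index subgroups, we can restore the balance by repeating pieces.

\begin{lem}\label{glue}
For each $j=k,k-1,\dots,0$ there is a balanced family of pieces of level $j$.
\end{lem}

\begin{proof}
For $j=k$, use single vertices with trivial groups. Take one star $\sigma$ from each orbit, with multiplicity proportional to $p(\sigma)/|G_\sigma|$. Now suppose that we have a balanced family of level $j\ge1$.

Let $U$ be a hyperplane and $\lambda=(j,f)$ a possible label of $U$. Cut the carrier of $U$ along the hyperplanes crossing $U$ on which $f<j$. A resulting component $\Pi$, together with $\lambda$, is called a \emph{portal}. It is a product of a complex with an edge dual to $U$, and so has two faces $\Pi^-$ and $\Pi^+$. By (C1) we may choose these signs $G$--invariantly.

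Suppose that a star $\sigma_x$ of $Z_i$ contains an edge dual to $U$ with label $\lambda$. By (P1) and convexity, $Z_i$ does not cross $U$. Its intersection with the carrier of $U$ is connected. By (P2), the star at each vertex of this intersection contains the edge dual to $U$, with label $\lambda$. By ($*$) and (P1), the intersection is exactly a face of a portal $\Pi$. We say that $Z_i$ is \emph{attached} to this face.

There are finitely many $H_i$--orbits of attached faces. For each of them, $H_i\cap G_\Pi$ acts cocompactly on $\Pi$, so it has finite index in the stabilizer $G_\Pi$. Apply Theorem \ref{finite} to all the $H_i$, separating $H_i$ from the nontrivial coset representatives of these finite index subgroups. We obtain $K\lhd G$ such that $K\cap H_i$ has finite index in $H_i$, and $K\cap G_\Pi\le H_i$ whenever $Z_i$ is attached to $\Pi$. Replace $H_i$ by $K\cap H_i$ and restore the balance. Now
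\begin{equation}\label{match}
H_i\cap G_\Pi=K\cap G_\Pi\quad\text{whenever $Z_i$ is attached to a face of $\Pi$.}
\end{equation}

Fix a portal $\Pi$, and an edge $e$ of $\Pi$ dual to $U$, with endpoints $x^\pm\in\Pi^\pm$. Sum (\ref{bal}) over the stars at $x^\pm$ that contain $e$ with label $\lambda$. For either sign, we find that the number of pairs $(i,H_ig)$ with $Z_i$ attached to $g\Pi^\pm$ is
$$C\cdot\mathbb P(U\text{ has label }\lambda).$$
By (\ref{match}), each $H_i$--orbit of such faces accounts for exactly $[G_\Pi:K\cap G_\Pi]$ pairs. So the orbits of attached faces of type $\Pi^-$ can be matched with those of type $\Pi^+$. Do this for one portal $\Pi$ in each $G$--orbit.

Form a finite graph of groups with vertex groups $H_i$. A matched pair, with $Z_i$ attached to $g\Pi^-$ and $Z_{i'}$ attached to $g'\Pi^+$, gives an edge with group $K\cap G_\Pi$. This group is embedded in $H_i$ and $H_{i'}$ by conjugation by $g$ and $g'$. Let $H'$ be the fundamental group of a connected component. It acts cocompactly, and freely on vertices, on the tree of spaces $Z'$ made of copies of the $Z_i$ joined by portals. The inclusions and the elements $gg'^{-1}$ define a homomorphism $H'\to G$ and an equivariant map $Z'\to X$.

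The edges of $Z'$ at a vertex $x$ map bijectively to the edges of $\sigma_x$ of colour at least $j$. Suppose that some of them span a cube in $X$. By ($*$), at most one of them has colour $j$. If none has, the cube lies in the old piece, by convexity. Otherwise the remaining edges span a cube in an attached face, and the whole cube lies in the portal. Thus $Z'\to X$ is a local isometry, and so an embedding with convex image. It follows that $H'\to G$ is injective.

With the inherited stars, $(Z',H')$ satisfies (P1) at level $j-1$. Condition (P2) is inherited for old edges. For a new edge it follows from ($*$), since the labels at its two ends agree. The orbits of vertices and their stars have not changed, so the new family is balanced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{folner}]
Take a balanced family $(Z_i,H_i)$ of level $0$. The edges of $Z_i$ at $x$ are now exactly the edges of $\sigma_x$. For an edge $e$ of $X$, put
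$$\Phi(e)=\{(i,H_ig):\ ge\subset Z_i\}\subset\bigsqcup_iH_i\backslash G .$$
Summing (\ref{bal}) over the stars at one endpoint of $e$ that contain $e$ gives $|\Phi(e)|\le C$. For a corner $(e,e')\in\mathcal K$, summing over the stars that contain both edges and using (\ref{good}) gives
$$|\Phi(e)\cap\Phi(e')|\ge(1-\eta)C.$$
Hence $|\Phi(e)\mathbin\triangle\Phi(e')|\le2\eta C$.

Let $\Phi=\Phi(e_0)$. Then $|\Phi|\ge(1-\eta)C$ and $\Phi(se_0)=\Phi s^{-1}$. So for $s\in F$,
$$|\Phi s\mathbin\triangle\Phi|=|\Phi\mathbin\triangle\Phi(se_0)|\le2\ell\eta C\le\frac{2\ell\eta}{1-\eta}\,|\Phi| .$$
Since $\ell$ was fixed before $\eta$, the theorem follows by taking $\eta$ small.
\end{proof}

\end{document}
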